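\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{proposition}{section}
\numberwithin{lemma}{section}
\numberwithin{corollary}{section}
\numberwithin{definition}{section}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\F}{\mathcal{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\orb}{\mathrm{orb}}
\begin{document}
\title{Simply connected four-manifolds with positive scalar curvature
and positive total $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

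\begin{abstract}
We determine, up to homeomorphism, the closed simply connected
four-manifolds which carry a metric with positive scalar curvature and
positive total $Q$-curvature, or equivalently a metric whose Schouten
tensor lies in the cone $\Gamma_2^+$. The only obstructions are the
theorem of Lichnerowicz and the strict Hitchin--Thorpe inequality:
such metrics exist on $k\CP\# l\bCP$ if and only if $l<5k+4$ and $k<5l+4$.
Outside this range we compute the supremum of the total $Q$-curvature
among metrics of positive scalar curvature. As a consequence, the infimum
of the Weyl functional on $k\CP\# l\bCP$ is $12\pi^2(l-k)$ whenever $l\ge 5k+4$.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed oriented Riemannian four-manifold, with Yamabe
constant $Y[g]$, Schouten tensor $A_g=\frac12(Ric_g-\frac16R_gg)$, and
$Q$-curvature $Q_g$. The integral
\begin{align}
\F([g])=\int_M\Big(\frac16R_g^2-\frac12|Ric_g|^2\Big)dvol_g
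=4\int_M\sigma_2(A_g)\,dvol_g=2\int_MQ_g\,dvol_g
\end{align}
depends only on the conformal class. The Chern--Gauss--Bonnet and
signature formulas relate it to the two halves of the Weyl tensor:
\begin{align}
\label{HT}
4\pi^2\big(2\chi(M)\pm3\tau(M)\big)=\F([g])+2\int_M|W_g^\pm|^2dvol_g .
\end{align}
We call $[g]$ {\it admissible} if $Y[g]>0$ and $\F([g])>0$. The class of an
Einstein metric of positive scalar curvature is an example. Chang, Gursky and
Yang \cite{CGY} proved that an admissible class contains a metric with
$R>0$ and $\sigma_2(A)>0$ pointwise, and hence with positive Ricci
curvature. Gursky and Viaclovsky \cite{GV} obtained this as the endpoint
of a fully nonlinear deformation starting from positive scalar curvature.

These theorems raise the question of which manifolds they apply to. The
fundamental group has to be finite, so the basic case is the simply connected
one. There are two classical obstructions. By (\ref{HT}), the strict
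Hitchin--Thorpe inequality $2\chi>3|\tau|$ holds, and by the theorem of
Lichnerowicz, $\tau=0$ if $M$ is spin. Write
\begin{align*}
M_{k,l}=k\CP\# l\bCP,\qquad\mbox{so that}\quad 2\chi+3\tau=5k+4-l .
\end{align*}
Our main result says that there is no further obstruction.

\begin{theorem}
\label{main}
Each of the manifolds
\begin{align}
\label{list}
\#k(S^2\times S^2)\quad(k\ge0),\qquad\qquad
M_{k,l}\quad(l<5k+4,\ k<5l+4),
\end{align}
with its standard smooth structure, carries an admissible conformal class.
Conversely, a closed simply connected four-manifold with an admissible
class is homeomorphic to one of these.
\end{theorem}

Combining this with \cite[Corollary 1.1 and Theorem 1.4]{GV}, statements which in
the admissible case are due to \cite{CGY} and to \cite{ChangYang},
\cite{Gursky99} respectively, we obtain:

\begin{corollary}
Every manifold in (\ref{list}) carries a metric with $R>0$ and
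$\sigma_2(A)>0$, and so with $0<2Ric<Rg$. Its conformal class has
nonnegative Paneitz operator and contains a metric of constant positive
$Q$-curvature. Up to homeomorphism, no other closed simply connected
four-manifold has a metric with $R>0$ and $\sigma_2(A)>0$.
\end{corollary}

The converse half of Theorem \ref{main} is well known. The problem of
realizing the list (\ref{list}) goes back to \cite{CGY}, where finitely many
of its members were obtained. Examples also come from the Einstein
metrics on del Pezzo surfaces (\cite{Tian}, \cite{Page}, \cite{CLW}) and
from the self-dual metrics on $k\CP$, $k\le3$ (\cite{LNN}). Very recently,
positive Einstein metrics were found on infinitely many four-manifolds,
among them all the $\#k(S^2\times S^2)$; see \cite{Ozuch}, \cite{LiSun},
\cite{BL}, and the account of admissible manifolds in \cite{Lai}.

The difficulty lies near the boundary of the region (\ref{list}). On the
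last line $l=5k+3$, formula (\ref{HT}) forces $\int|W^+|^2<2\pi^2$, however
large $b^+=k$ may be. We know of no earlier example on this line with
$k\ge2$. Ordinary connected sums do not help, since each of them lowers
$\F$ by $16\pi^2$, which is the largest value $\F$ can take when $Y>0$.

Our second result concerns the manifolds which are not on the list. For
these the upper bound given by (\ref{HT}) turns out to be sharp.

\begin{theorem}
\label{second}
If $l\ge5k+4$, then
\begin{align*}
\sup\Big\{\int_{M_{k,l}}Q_g\,dvol_g\ :\ R_g>0\Big\}=2\pi^2(5k+4-l).
\end{align*}
\end{theorem}

Gursky \cite{Gursky98} proved that $\int|W^+|^2\ge\frac43\pi^2(2\chi+3\tau)$
when $Y[g]\ge0$ and $b^+>0$. Together with (\ref{HT}) and the two
theorems above, this gives:

\begin{corollary}
\label{weyl}
Let $l\ge k\ge1$ and $j=5k+4-l$. Let $w^+$ be the infimum of $\int|W^+|^2$
over metrics of positive scalar curvature on $M_{k,l}$. If $j>0$, then
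$\frac43\pi^2j\le w^+<2\pi^2j$. If $j\le0$, then $w^+=0$, and consequently
\begin{align}
\label{kob}
\inf_g\int_{M_{k,l}}|W_g|^2dvol_g=12\pi^2(l-k).
\end{align}
\end{corollary}

The invariant (\ref{kob}) was introduced by Kobayashi \cite{Kob85}. Its value
was known when $l$ is large compared with $k$, from the existence of
anti-self-dual metrics \cite{Taubes}. For instance, \cite{RS} and connected
sums give it for $l\ge10k$. An anti-self-dual metric cannot have positive
scalar curvature when $k\ge1$, so $w^+$ is not attained when $j\le 0$.

The proofs use connected sums at orbifold points. A sum along
$S^3/\Gamma$ lowers $\F$ by only $16\pi^2/|\Gamma|$, and a compactified
Ricci-flat ALE space returns exactly this amount, whichever way it is
oriented. We start from a quotient of $S^4$ by a large cyclic group and
remove its two singular points in stages. The main new ingredient is
Lemma \ref{tower}. It provides arbitrarily long towers of such lossless sums,
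with alternating orientations, along which $b^+$ grows while the total
self-dual Weyl energy stays bounded. Closing a tower up does lose something, but
less than the quotient of $S^4$ provides.

The gluing is that of Kobayashi \cite{Kob85}, \cite{Kob87}, and the
pieces being glued are all known. Ricci-flat bubbles of both orientations
have been used before, for example in \cite{BK}. The bookkeeping for
T-singularities is borrowed from toric geometry (\cite{KSB}, \cite{AK},
\cite{Sym}), and the smooth structures are identified by a theorem of
Behrens, Cavalcanti and Klaasse \cite{BCK}.

Section \ref{sums} contains the gluing. In Sections \ref{toric} and
\ref{smooth} we reduce the construction of metrics to a problem about cyclic lists
of vectors in $\Z^2$. Theorem \ref{main} is proved in Section \ref{pf1} and
Theorem \ref{second} in Section \ref{pf2}. In Section \ref{ex} we write out
two examples on the line $l=5k+3$.

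\section{Connected sums}
\label{sums}

By an {\it orbifold} we mean a compact connected oriented four-dimensional
orbifold with isolated singularities. Each point $p$ has a neighborhood
modelled on $\R^4/\Gamma_p$, where $\Gamma_p\subset SO(4)$ is finite and acts
freely on $S^3$. With
$\chi_{\orb}(X)=\chi(X)-\sum_p(1-|\Gamma_p|^{-1})$ we have
\begin{align}
\label{CGB}
8\pi^2\chi_{\orb}(X)=\F([g])+\int_X|W_g|^2dvol_g .
\end{align}
A conformal class is {\it positive} if the conformally invariant quadratic form
$\mathcal{E}(\phi)=\int(6|\nabla\phi|^2+R\phi^2)\,dvol$ has positive lowest
eigenvalue. Equivalently, the class contains a metric with $R>0$.

\begin{definition}
We let $q(X)$ be the supremum of $\F([g])/4\pi^2$ over the positive conformal
classes on $X$.
\end{definition}

This does not depend on the orientation. A manifold $M$ has an admissible class
if and only if $q(M)>0$. The round metric gives $q(S^4/\Gamma)\ge4/|\Gamma|$
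for the suspension $S^4/\Gamma$ of $S^3/\Gamma$, and the Fubini--Study metric gives
$q(\CP)\ge3$.

\begin{lemma}
\label{sum}
Suppose that $X$ and $X'$ have positive classes. Let $X\#_\Gamma X'$ be
obtained by removing neighborhoods of $p\in X$ and $p'\in X'$ and identifying
the links $S^3/\Gamma$ by an orientation-reversing isometry. Then
\begin{align*}
q(X\#_\Gamma X')\ge q(X)+q(X')-\frac{4}{|\Gamma|}.
\end{align*}
\end{lemma}

\begin{proof}
Let $g$ represent a positive class on $X$. In normal coordinates at $p$,
replace $g$ by $\delta+\eta(r/\epsilon)(g-\delta)$, where $\delta$ is the Euclidean
metric and $\eta$ is a cutoff function vanishing near $0$ and equal to $1$ on
$[1,\infty)$. These metrics have uniformly bounded curvature, agree with $g$ for
$r\ge\epsilon$, and tend to $g$ in $C^1$. So the Weyl energy and the lowest
eigenvalue of $\mathcal E$ converge as $\epsilon\to0$. We may therefore assume that
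$g$ is flat near $p$, and likewise on $X'$.

Make a conformal change so that a punctured neighborhood of $p$ becomes the
cylinder $[0,\infty)\times S^3/\Gamma$. In the original metric $\mathcal E$
controls the $H^1$ norm, and hence $\int\phi^2r^{-2}$ by Hardy's inequality. In the
new metric this says that $\mathcal E(\phi)\ge c\|\phi\|_{L^2}^2$ for compactly
supported $\phi$, with $c>0$. Do the same on $X'$, and join the two cylinders
into a neck of length $L$. Take cutoff functions on the neck with
$\eta_1^2+\eta_2^2=1$ and $|\nabla\eta_i|\le C/L$. Then
\begin{align*}
\mathcal E(\phi)=\sum_i\mathcal E(\eta_i\phi)-6\sum_i\int|\nabla\eta_i|^2\phi^2
\ge(c-CL^{-2})\|\phi\|_{L^2}^2 ,
\end{align*}
so the new class is positive for large $L$. The neck is conformally flat, so the Weyl
energies add. Since
$\chi_{\orb}(X\#_\Gamma X')=\chi_{\orb}(X)+\chi_{\orb}(X')-2/|\Gamma|$,
the lemma follows from (\ref{CGB}).
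\end{proof}

\begin{lemma}
\label{ALE}
Let $Z$ be a Ricci-flat ALE four-manifold asymptotic to $\R^4/\Gamma$, and let
$\widehat Z$ be the orbifold obtained by adding a point at infinity. Then
$q(\widehat Z)\ge4/|\Gamma|$.
\end{lemma}

\begin{proof}
At infinity $g-\delta=O(r^{-2})$, with corresponding decay of derivatives. Cut off
$g-\delta$ on $\rho\le r\le2\rho$ to get a metric $g_\rho$ which is Euclidean
for $r\ge2\rho$. Its curvature on this annulus is $O(\rho^{-4})$. By Hardy's
inequality on $Z$, for large $\rho$ and compactly supported $\phi$,
\begin{align*}
\mathcal E_{g_\rho}(\phi)\ge c\int_Z(1+r^2)^{-1}\phi^2 .
\end{align*}
By inversion, $[g_\rho]$ extends to a smooth conformal class on $\widehat Z$.
Functions vanishing near the added point are dense in $H^1(\widehat Z)$, so this
class is positive. As $\rho\to\infty$ its Weyl energy tends to that of $Z$, which
is $8\pi^2(\chi(Z)-|\Gamma|^{-1})$ by the Chern--Gauss--Bonnet formula with
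boundary. Since $\chi_{\orb}(\widehat Z)=\chi(Z)+|\Gamma|^{-1}$, the
lemma follows from (\ref{CGB}).
\end{proof}

\section{Toric orbifolds}
\label{toric}

\begin{definition}
A {\em cycle} is a cyclically ordered list $v_1,\dots,v_N$, $N\ge2$, of
primitive vectors in $\Z^2$, each defined up to sign, in which consecutive
vectors are linearly independent. A {\em corner} is an ordered pair $(u,v)$ of
consecutive vectors, and its {\em order} is $n(u,v)=|\det(u,v)|$. Its {\em angle} is
the angle in $(0,\pi)$ through which the line $\R u$ must be turned
counterclockwise to reach $\R v$. The angles add up to $\nu\pi$ for an integer
$\nu\ge1$, the {\em degree} of the cycle.
\end{definition}

A cycle defines an orbifold $X(v_1,\dots,v_N)$ in the usual way (\cite{OR}).
Divide the boundary of a disc $D$ into $N$ arcs, and in $D\times\R^2/\Z^2$
collapse the circle in the direction $v_i$ over the $i$-th arc. The corners
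correspond to the fixed points of the torus. If the signs are chosen so that
$\det(u,v)>0$, then a neighborhood of the corner $(u,v)$ is the affine toric surface
of the cone spanned by $u$ and $v$. This is $\C^2/\Gamma$, with $\Gamma$ cyclic of
order $n(u,v)$. We orient $X$ so that these neighborhoods have their complex
orientation. There are no other singular points, because the $v_i$ are primitive.

For $N=2$ we have $\nu=1$ and $X(u,v)=S^4/\Gamma$. The next case supplies our
building blocks.

\begin{proposition}
\label{triangle}
Let $X$ be defined by a cycle of three vectors, whose corners have orders
$n_0,n_1,n_2$. Then $b_1(X)=0$, $b_2(X)=1$, $b^+(X)=\nu-1$, and
\begin{align}
\label{triq}
q(X)\ge\frac4{n_0}-\frac{(n_0-n_1-n_2)^2}{n_0n_1n_2}.
\end{align}
\end{proposition}

\begin{proof}
The degree is $1$ or $2$. Reversing the cyclic order reverses the orientation
and replaces $\nu$ by $3-\nu$, so we may assume $\nu=2$. With suitable signs and
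numbering, the three vectors then span a complete fan and satisfy $\sum n_iv_i=0$.
Hence $X$ is a compact complex toric surface with $b_1=0$ and $b_2=b^+=1$. It equals
$S^5/K$, where $K\subset T^3$ is the kernel of the homomorphism $T^3\to T^2$
given by the $v_i$.

Let $\theta_0$ be the standard contact form on $S^5\subset\C^3$, and put
$\phi=\sum n_i|z_i|^2$ and $\theta=\phi^{-1}\theta_0$. The Reeb field of $\theta$
generates the identity component of $K$, so the Levi form of $\theta$ descends to a
K\"ahler metric $g$ on $X$. By a theorem of Webster \cite{Webster}, the Bochner
tensor of $g$ is the Chern--Moser tensor of $S^5$, which vanishes. In complex
dimension two this means that $W_g^-=0$. These are the Bochner--K\"ahler metrics
of \cite{Bryant} and \cite{DG}.

To see that $[g]$ is positive, we use the transformation law for the Webster scalar
curvature \cite{JL}; compare \cite{AC}. In dimension five, with
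$\theta_0=\phi\theta$, it reads
\begin{align*}
(3\Delta_b+R_\theta)\phi=R_{\theta_0}\phi^2 .
\end{align*}
On invariant functions $\Delta_b=-\Delta_g$, and $R_\theta=\frac12R_g$. Therefore
$(-6\Delta_g+R_g)\phi=2R_{\theta_0}\phi^2>0$, and $\phi^2g$ has positive scalar
curvature.

The invariant curves $D_i$ satisfy $D_i\cdot D_j=n_in_j/(n_0n_1n_2)$, and
$c_1=\sum D_i$. Thus
\begin{align*}
c_1^2=\frac{(n_0+n_1+n_2)^2}{n_0n_1n_2},\qquad
\chi_{\orb}=\frac1{n_0}+\frac1{n_1}+\frac1{n_2}.
\end{align*}
Since $W^-=0$ and $p_1=c_1^2-2c_2$, we have
$\int|W|^2=4\pi^2(c_1^2-2\chi_{\orb})$. By (\ref{CGB}),
$\F/4\pi^2=4\chi_{\orb}-c_1^2$, and this equals the right hand side of (\ref{triq}).
\end{proof}

To {\it insert} a primitive vector $w$ into a corner $(u,v)$ is to replace
$u,v$ by $u,w,v$ in the cycle. We require $w$ to be independent of $u$ and of $v$.
The {\it loss} of the insertion is
\begin{align}
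\label{loss}
\frac{(n_0-n_1-n_2)^2}{n_0n_1n_2},\qquad
n_0=n(u,v),\quad n_1=n(u,w),\quad n_2=n(w,v).
\end{align}

\begin{proposition}
\label{insert}
Suppose that a cycle of degree $\nu$ is obtained from a cycle of two vectors,
with corners of order $n$, by insertions of total loss $\Lambda$. Then its
orbifold $X$ satisfies
\begin{align*}
b_1(X)=0,\qquad b^+(X)=\nu-1,\qquad q(X)\ge\frac4n-\Lambda .
\end{align*}
\end{proposition}

\begin{proof}
This holds for two vectors. Inserting $w$ into $(u,v)$ replaces $X$ by
$X\#_\Gamma X(u,w,v)$, where the sum is taken at the corner $(u,v)$ of $X$ and the
corner $(v,u)$ of $X(u,w,v)$. The angles of these two corners add up to $\pi$, so
$\nu-1$ is additive. So are $b_1$ and $b^+$, because lens spaces are rational
homology spheres. By Lemma \ref{sum} and (\ref{triq}), $q$ drops by at most the
loss.
\end{proof}

We will usually insert several vectors at once. For $u=(y,x)$ and $v=(y',x')$ with
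$y,y'>0$, put
\begin{align*}
e(u,v)=\frac{(y-y')^2}{y\,y'\,n(u,v)} .
\end{align*}

\begin{lemma}
\label{subdivide}
Let $(u,v)$ be a corner, with any choice of signs. Let $u=w_0,w_1,\dots,w_r=v$ be
distinct primitive vectors in the convex cone spanned by $u$ and $v$, listed in angular
order, and insert $w_1,\dots,w_{r-1}$.\\
(i) The degree is unchanged if $\det(u,v)>0$. It increases by $r-1$ if
$\det(u,v)<0$.\\
(ii) If the $w_i$ lie on the segment from $u$ to $v$, there is no loss.\\
(iii) If $u$ and $v$ have positive first coordinates, the total loss is
$\sum_ie(w_{i-1},w_i)-e(u,v)$.
\end{lemma}

\begin{proof}
The angle of the corner $(w_{i-1},w_i)$ is the Euclidean angle between the two vectors
if $\det(u,v)>0$, and its supplement otherwise. This gives (i). In case (ii),
$n_0=n_1+n_2$ at each insertion. For (iii) it is enough to take $r=2$. Write
$w_i=y_i(1,m_i)$, $\mu_i=|m_i-m_{i-1}|$ and $\gamma_i=y_i^{-1}-y_{i-1}^{-1}$. Then
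$n_1=y_0y_1\mu_1$, $n_2=y_1y_2\mu_2$ and $n_0=y_0y_2(\mu_1+\mu_2)$. So (\ref{loss}) equals
\begin{align*}
\frac{(\mu_2\gamma_1-\mu_1\gamma_2)^2}{\mu_1\mu_2(\mu_1+\mu_2)}
=\frac{\gamma_1^2}{\mu_1}+\frac{\gamma_2^2}{\mu_2}
-\frac{(\gamma_1+\gamma_2)^2}{\mu_1+\mu_2}.
\end{align*}
The three fractions on the right are $e(w_0,w_1)$, $e(w_1,w_2)$ and $e(u,v)$.
\end{proof}

\section{Removing the singularities}
\label{smooth}

\begin{definition}
Let $(u,v)$ be a corner of order $n$, with signs chosen so that $\det(u,v)>0$.
Write $v-u=mf$ with $f$ primitive and $m>0$. We call $(u,v)$ a {\em T-corner} if
$d=m^2/n$ is an integer, and we call $d$ its {\em content}.
\end{definition}

If the given signs have $\det(u,v)<0$, one uses $u+v$ in place of $v-u$. A smooth
corner, that is, one of order $1$, is a T-corner of content $1$.

For a T-corner put $h=\det(u,f)=n/m$, so that $m=dh$. In a suitable basis
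$u=(h,\alpha)$ and $v=(h,\alpha+dh)$, with $\alpha$ prime to $h$. With respect to the
sublattice $h\Z\times\Z$, this cone defines the surface $\{xy=z^{dh}\}\subset\C^3$.
Hence the corner is the T-singularity (\cite{KSB})
\begin{align}
\label{cone}
\{xy=z^{dh}\}/\Z_h,\qquad
\zeta\cdot(x,y,z)=(\zeta x,\zeta^{-1}y,\zeta^az),
\end{align}
for some $a$ prime to $h$. Choose nonzero $c_1,\dots,c_d\in\C$ of distinct moduli,
and let
\begin{align}
\label{milnor}
Z=\Big\{xy=\prod_{i=1}^d(z^h-c_i)\Big\}\Big/\Z_h .
\end{align}
The surface in braces is simply connected, has Euler characteristic $dh$ and negative
definite intersection form, and $\Z_h$ acts freely on it. So
\begin{align}
\label{topZ}
b_1(Z)=b^+(Z)=0,\qquad\chi(Z)=d .
\end{align}
The Gibbons--Hawking metric \cite{GH} with centers at the roots of
$\prod(z^h-c_i)$ descends to a Ricci-flat ALE metric on $Z$, asymptotic to the
cone (\ref{cone}); see \cite{Suvaina} or \cite{Wright}.

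To identify the manifolds that result, we use the following notion. A {\it boundary
Lefschetz fibration} of a closed oriented four-manifold over the closed disc $D$ is a
smooth map $F:M\to D$ with connected fibres and two further properties. Along
$F^{-1}(\partial D)$ it has the local form
$(x_1,\dots,x_4)\mapsto(x_1^2+x_2^2,x_3)$. Over the interior of $D$ it is a Lefschetz
fibration: its critical values are distinct, and its critical points have the form
$z_1z_2$ in orientation-preserving charts.

\begin{theorem}[\cite{BCK}]
\label{BCKthm}
A closed four-manifold with a boundary Lefschetz fibration over the disc is
diffeomorphic to $(S^1\times S^3)\# l\bCP$, to $M_{k,l}$, or to
$\#k(S^2\times S^2)$, for some $k,l\ge0$.
\end{theorem}

\begin{proposition}
\label{reduce}
In the situation of Proposition \ref{insert}, suppose that all corners of the final
cycle are T-corners, and let $E$ be the sum of their contents. Put $k=\nu-1$ and
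$l=E-2-k$. Replacing each corner by the manifold (\ref{milnor}) gives a closed
manifold $M$ with
\begin{align*}
q(M)\ge\frac4n-\Lambda .
\end{align*}
It is diffeomorphic to $M_{k,l}$, or else $k=l$ and it is diffeomorphic to
$\#k(S^2\times S^2)$.
\end{proposition}

\begin{proof}
We first describe $M$ as a smooth manifold, using the almost toric fibration of $Z$
(compare \cite{Sym}). On the cone (\ref{cone}), the fibres of
\begin{align*}
\Phi=(|x|^2-|y|^2,\ |z|^2)
\end{align*}
are the torus orbits. So we may use $\Phi$ to identify a neighborhood of the corner in
$D$ with a neighborhood of the origin in a half-plane. This makes $D$ a smooth disc.
Away from the corners, the orbit map $X\to D$ is a submersion over the interior and has
the required local form over $\partial D$.

Now replace the equation of the cone by
\begin{align*}
xy=z^{dh}+\eta\cdot\Big(\prod_{i=1}^d(z^h-c_i)-z^{dh}\Big).
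\end{align*}
Here $\eta$ is a cutoff function of $|x|^2+|y|^2+|z|^2$ equal to $1$ near the origin,
and the $c_i$ are very small. Doing this at each corner defines $M$, and the maps
$\Phi$ extend the orbit map to $F:M\to D$.

Where $\eta\ne1$, the surface is smoothly close to the cone, and $F$ retains its local
forms. Where $\eta=1$, the map $(|x|^2-|y|^2,z)$ is the orbit map of the circle action
$(x,y)\mapsto(e^{it}x,e^{-it}y)$, and it is a submersion unless $x=y=0$. Hence $F$ has
connected fibres and the required form along $z=0$. Its only other critical points are the
$d$ points $x=y=0$, $z^h=c_i$, and these have distinct images. At such a point $x$ and
$y$ are coordinates. After linear changes in $y$ and in the target, the quadratic part
of $F$ is
\begin{align*}
|x|^2-|y|^2+2i\,\mathrm{Re}(xy)=(x+i\bar y)(\bar x+iy).
\end{align*}
The two factors are oriented coordinates. The higher order terms can be cut off near the
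point without creating new critical points. Thus $M$ has a boundary Lefschetz fibration.

By Proposition \ref{insert} and (\ref{topZ}), $b_1(M)=0$ and $b^+(M)=k$. The complement
of the corners in $X$ has Euler characteristic zero, so $\chi(M)=E$ and $b^-(M)=l$.
Theorem \ref{BCKthm} now gives the diffeomorphism type.

It remains to estimate $q(M)$. The piece inserted at a corner is the preimage of a ball
under the orbit map of the circle action, so it is diffeomorphic to the corresponding compact
part of the Gibbons--Hawking quotient $Z$. Every diffeomorphism of a lens space or of $S^3$ is
isotopic to an isometry (\cite{Bonahon}, \cite{Cerf}). Hence $M$ is obtained from $X$ by sums,
as in Lemma \ref{sum}, with the orbifolds $\widehat Z$. By Lemma \ref{ALE}, these sums do not
lower $q$.
\end{proof}

\begin{remark}
Theorem \ref{BCKthm} is needed only to recognize the smooth structure. The group
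$\pi_1(M)$ is the quotient of $\Z^2$ by the vectors of the cycle and the vectors $f$ of its
corners, and it is trivial in every example below. If $k\ne l$, the intersection form is odd by
the theorem of Lichnerowicz. The homeomorphism type then follows from \cite{Donaldson} and
\cite{Freedman}.
\end{remark}

\section{Proof of Theorem \ref{main}}
\label{pf1}

We begin with the converse statement. Let $M$ be simply connected with an admissible
class. If $M$ is spin then $\tau(M)=0$, and $M$ is homeomorphic to
$\#k(S^2\times S^2)$ by Freedman's theorem \cite{Freedman}. Otherwise the intersection form
is odd. It is then diagonalizable, by Donaldson's theorem \cite{Donaldson} in the definite
case, so $M$ is homeomorphic to some $M_{k,l}$. The inequalities in (\ref{list}) follow from
(\ref{HT}).

For existence, we call a cycle {\it good of type $(k,j)$} if it satisfies the
hypotheses of Proposition \ref{reduce} with
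\begin{align*}
\Lambda<\frac4n,\qquad\nu=k+1,\qquad E=6k+6-j .
\end{align*}
If $j\ne4k+4$, such a cycle yields an admissible class on $M_{k,\,5k+4-j}$.

\subsection*{Some T-corners}

For integers $s\ge0$ and $y\ge1$, define the primitive vectors
\begin{align*}
P(s,y)=(y,\,sy+1),\qquad P'(s,y)=(y,\,-sy-1).
\end{align*}
The following table is checked by direct computation. The third column gives $v-u$
when the determinant is positive, and $u+v$ when it is negative. In the last two rows
$b\in\{1,2,4\}$, and $t$ is any integer.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\small
\begin{tabular}{c|l|c|c|c}
&corner $(u,v)$&$\det(u,v)$&$v-u$ or $u+v$&content\\\hline
(a)&$P(s,y),\ P(s+d,y)$&$dy^2$&$dy\,(0,1)$&$d$\\
(b)&$P(s,y),\ P(s-2,y+2)$&$-2(y+1)^2$&$2(y+1)\,(1,s-1)$&$2$\\
(c)&$P(s,y),\ P(s-4,y+1)$&$-(2y+1)^2$&$(2y+1)\,(1,s-2)$&$1$\\
(d)&$P(0,y),\ P'(0,y)$&$-2y$&$2y\,(1,0)$&$2y$\\
(e)&$(t,-1),\ (t-b,-1)$&$-b$&$(2t-b,-2)$&$6-b-4/b$\\
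(f)&$(1,t),\ (1,t-b)$&$-b$&$(2,2t-b)$&$6-b-4/b$
\end{tabular}
\end{center}
The {\it mirror image} of a corner is obtained by changing the sign of the second
coordinates and reversing the order. It has the same determinant and the same content.

\subsection*{The tower}

Let $C(s,y)$ denote the corner $(P'(s,y),P(s,y))$. Its determinant is $2y(sy+1)$.
Fix $b_1,\dots,b_r\in\{1,2,4\}$ with even sum, and put
\begin{align}
\label{data}
2y_0=\sum_{i=1}^rb_i,\qquad j=\sum_{i=1}^r\frac4{b_i}.
\end{align}

\begin{lemma}
\label{tower}
Let $y\ge y_0$ with $y\equiv y_0\pmod2$, and let $s\ge0$. If $y>y_0$, assume that
$s\ge y-2$. Then $C(s,y)$ can be divided into T-corners by insertions without loss.
The degree increases by $y-y_0+r-1$, and the total content of the new corners is
\begin{align}
\label{content}
2s+4y+6(r-y_0)-j .
\end{align}
\end{lemma}

\begin{proof}
We use three moves. Each subdivides a segment, so by Lemma \ref{subdivide} none of
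them has any loss.

{\it Lowering $s$.} For $0\le s'<s$, the vectors $P'(s',y)$ and $P(s',y)$ lie on the
segment from $P'(s,y)$ to $P(s,y)$. Inserting them replaces $C(s,y)$ by $C(s',y)$
together with a corner of type (a) and its mirror image. These two corners have total content
$2(s-s')$, and the degree is unchanged.

{\it Lowering $y$.} Let $y\ge3$ and $p=(y-1)^2=y(y-2)+1$. The four vectors
\begin{align*}
P'(y-2,y)&=(y,-p),&P'(y,y-2)&=(y-2,-p),\\
-P(y,y-2)&=(2-y,-p),&-P(y-2,y)&=(-y,-p)
\end{align*}
lie in this order on a segment, whose endpoints have negative determinant. Inserting the
middle two replaces $C(y-2,y)$ by $C(y,y-2)$ together with a corner of type (b) and its
mirror image. These two corners have total content $4$, and the degree increases by $2$.

{\it The last move.} Divide the segment from $P'(0,y_0)=(y_0,-1)$ to
$-P(0,y_0)=(-y_0,-1)$ into pieces of lengths $b_1,\dots,b_r$. This replaces $C(0,y_0)$ by $r$
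corners of type (e), of total content $6r-2y_0-j$. The degree increases by $r-1$.

If $y=y_0$, we lower $s$ to $0$ and make the last move, which gives the stated values. If
$y>y_0$, we lower $s$ to $y-2$, then lower $y$, and apply induction to $C(y,y-2)$. The degree
increases by $2+(y-2-y_0+r-1)$, and the total content is
\begin{align*}
2(s-y+2)+4+\big(2y+4(y-2)+6(r-y_0)-j\big),
\end{align*}
which equals (\ref{content}).
\end{proof}

\begin{proposition}
\label{long}
With the notation (\ref{data}), there is a good cycle of type $(k,j)$ for every $k\ge r-1$
with $k\equiv r-1\pmod2$. There is also a good cycle of type $(k,1)$ for every odd $k\ge3$.
\end{proposition}

\begin{proof}
Put $H=y_0+k-r+1$. Let $y$ be the largest integer with $y\equiv y_0\pmod2$ and
$y\le\max\{y_0,\,H/2+1\}$, and let $s=H-y$. Then $s$ is even, and
\begin{align*}
0\le s\le y+1,\qquad s\ge y-2\ \mbox{ if }y>y_0 .
\end{align*}
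Start with the cycle of the two vectors $P'(s,y)$ and $P(s,y)$, for which $n=2y(sy+1)$.
Apply Lemma \ref{tower} to its corner $C(s,y)$. Subdivide the other corner, which has negative
determinant, as follows:
\begin{align}
\label{arcs}
\begin{split}
&P(s,y),\ P(s-2,y+2),\ \dots,\ P(0,H),\\
&\qquad P'(0,H),\ \dots,\ P'(s-2,y+2),\ P'(s,y).
\end{split}
\end{align}
The slopes of these vectors strictly decrease, so Lemma \ref{subdivide} applies. We get one
corner of type (d), and $s$ corners which are of type (b) or mirror images of such. The degree
increases by $s$. Altogether,
\begin{align*}
\nu&=1+(y-y_0+r-1)+s=k+1,\\
E&=\big(2s+4y+6(r-y_0)-j\big)+2s+2H=6(H+r-y_0)-j=6k+6-j .
\end{align*}

All of the loss comes from (\ref{arcs}). The quantity $e$ vanishes for the corner being
subdivided and for the corner of type (d). For a corner of type (b) from first coordinate $t$ to
first coordinate $t+2$,
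\begin{align}
\label{eb}
e=\frac{2}{t(t+2)(t+1)^2}\le\frac2{t^2(t+2)^2}
\le\frac13\Big(\frac1{t^3}-\frac1{(t+2)^3}\Big).
\end{align}
Summing over both halves of (\ref{arcs}) gives
\begin{align}
\label{Lam}
\Lambda<\frac2{3y^3}.
\end{align}
On the other hand $sy+1\le y^2+y+1\le3y^2$, so
\begin{align*}
\frac4n=\frac2{y(sy+1)}\ge\frac2{3y^3}>\Lambda .
\end{align*}
Thus the cycle is good.

Now let $k\ge3$ be odd. Take $r=1$ and $b_1=4$, so that $y_0=2$ and $j=1$, and define $H,y,s$
as above with $k-1$ in place of $k$. Then $H=k+1\ge4$ and $y$ are even, and $2\le s\le y$. This time
start with the two vectors $P'(s,y)$ and $P(s+6,y)$, for which $n=2y((s+3)y+1)$. Insert
$P(s,y)$ into the corner $(P'(s,y),P(s+6,y))$. This has no loss and does not change the degree. It produces
$C(s,y)$, to which we apply Lemma \ref{tower}, and a corner of type (a) with content $6$. In the
other corner use (\ref{arcs}), with its first line replaced by
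\begin{align*}
P(s+6,y),\ P(s+4,y+2),\ \dots,\ P(8,H-2),\ P(4,H-1),\ P(0,H).
\end{align*}
Compared with the cycle of type $(k-1,1)$, one corner of type (b) has been replaced by two of
type (c), and there is the extra corner of content $6$. So $\nu$ has increased by $1$ and $E$ by $6$,
as required. For a corner of type (c) from first coordinate $t$ to first coordinate $t+1$,
\begin{align*}
e=\frac1{t(t+1)(2t+1)^2}\le\frac13\Big(\frac1{t^3}-\frac1{(t+1)^3}\Big),
\end{align*}
so (\ref{Lam}) still holds. Since $y\ge2$, we have $(s+3)y+1\le y^2+3y+1\le3y^2$, and again
$\Lambda<4/n$.
\end{proof}

\subsection*{Completion of the proof}

Reversing the orientation if necessary, we need only treat $M_{k,l}$ with $k\le l<5k+4$, and the
spin manifolds. Put $j=5k+4-l$, so that $1\le j\le4k+4$.

(1) {\it $j=1$.} For even $k$, use Proposition \ref{long} with $r=1$ and $b_1=4$. For odd
$k\ge3$, use its second statement. For $k=1$, start with $(5,-2),(5,3)$, and insert $(5,2)$ after
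$(5,3)$, with no loss. The three corners have contents $1,5,5$ and the degree is $2$, so the cycle is
good of type $(1,1)$.

(2) {\it $2\le j\le k$.} Choose $r\in\{j-1,j\}$ with $r-1\equiv k\pmod2$. If $r=j$, let all
$b_i=4$. If $r=j-1$, let $b_1=2$ and all other $b_i=4$. Proposition \ref{long} applies.

(3) {\it $k+1\le j\le4k+2$.} Let $r=k+1$. Every integer from $r$ to $4r$ except $4r-1$ is a sum
of $r$ terms from $\{1,2,4\}$. So we can choose $b_i\in\{1,2,4\}$ with $\sum4/b_i=j$. Let
$n=\sum b_i$, and start with the vectors $(1,0),(1,n)$. The corner $((1,0),(1,n))$ is a T-corner
of content $n$. Divide the other corner into $r$ corners of type (f), with lengths $b_i$. There is no
loss, $\nu=r$, and $E=n+(6r-n-j)$. The cycle is good of type $(k,j)$.

(4) {\it $l=k+1$ with $k\ge1$, or $l=k\ge2$.} Use the construction in (3) with $r=k$, taking
$(b_i)=(4,1,\dots,1)$ in the first case and $(b_i)=(2,1,\dots,1)$ in the second. This gives a good
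cycle of type $(k-1,j-6)$ with $n\ge3$. Subdivide the corner $((1,0),(1,n))$ at $(1,2)$ and, if
$n>3$, at $(1,3)$. Then insert $(0,1)$, which is the midpoint of $-(1,0)$ and $(1,2)$, into the corner
$((1,0),(1,2))$. There is no loss, $E$ is unchanged, and $\nu$ increases by $1$. So the cycle is good of
type $(k,j)$. The invariant sphere belonging to $(1,2)$ joins two smooth corners and has
self-intersection $\pm\det((0,1),(1,3))=\pm1$. Hence $M$ is not spin, and $M=M_{k,l}$.

(5) {\it $k\le l\le1$.} We have $q(S^4)\ge4$ and $q(\bCP)\ge3$, and Lemma \ref{sum} gives
$q(\CP\#\bCP)\ge2$.

(6) {\it The spin manifolds.} Start with $(1,0),(1,k+1)$, and divide both corners into steps of
length $1$. There is no loss, all corners are smooth, and the cycle is good of type $(k,4k+4)$. The
invariant spheres generate the second homology (\cite{OR}), and their self-intersections are $0$ or
$\pm2$. So the manifold is $\#k(S^2\times S^2)$.

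These cases exhaust the list (\ref{list}). \qed

\section{Proof of Theorem \ref{second}}
\label{pf2}

We must show that $q(M_{k,l})=5k+4-l$ when $l\ge5k+4$. The inequality $\le$ follows from
(\ref{HT}). By Lemma \ref{sum}, a connected sum with $\bCP$ lowers $q$ by at most $1$. So it is enough
to prove the following.

\begin{proposition}
For every $k\ge0$ we have $q(M_{k,\,5k+4})\ge0$.
\end{proposition}

\begin{proof}
Let $a$ be a positive integer, let $b=a+1$, and consider the primitive vectors
\begin{align*}
v_0&=(a,b),&v_1&=(a,a+b),&v_2&=(-b,a+b),\\
v_3&=(-b,a),&v_4&=(-a-b,a),&v_5&=(-a-b,-b),
\end{align*}
together with $v_6=-v_0$. They satisfy
\begin{align*}
v_{i+1}=v_i+\det(v_i,f_i)f_i,
\end{align*}
where $f_i=(0,1)$ for even $i$ and $f_i=(1,0)$ for odd $i$. Hence
$\det(v_i,v_{i+1})=\det(v_i,f_i)^2>0$, and each $(v_i,v_{i+1})$ is a T-corner of content $1$. The
six angles add up to $\pi$. Repeat the list $v_0,\dots,v_5$ a total of $k+1$ times. The resulting
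cycle has $\nu=k+1$ and $E=6k+6$.

This cycle is obtained from $v_0,v_1$ by $6k+4$ insertions. The first period is completed by
inserting $v_2,\dots,v_5$. Each further period is placed in a corner $(v_5,v_0)$ by inserting
$v_2,v_0,v_1,v_3,v_4,v_5$ in this order, each in its final position. As $a\to\infty$, the vectors
$v_i/a$, $0\le i\le5$, tend to
\begin{align*}
(1,1),\quad(1,2),\quad(-1,2),\quad(-1,1),\quad(-2,1),\quad(-2,-1),
\end{align*}
which are pairwise independent. So every order which occurs along the way lies between $ca^2$ and
$Ca^2$, for absolute constants $c,C>0$. By (\ref{loss}), each loss is $O(a^{-2})$. Proposition
\ref{reduce} gives $q(M_{k,\,5k+4})\ge-C(k)a^{-2}$, and we let $a\to\infty$.
\end{proof}

\begin{remark}
The vectors $f_i$ are the standard vanishing cycles of an elliptic surface. The construction
depends on the fact that their total monodromy is $\pm1$, which leaves us free to choose $v_0$ as
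large as we like.
\end{remark}

\section{Examples}
\label{ex}

We write out two cases of Proposition \ref{long} with $j=1$.

(1) $M=2\CP\#13\bCP$. Here $H=4$ and $y=s=2$. The cycle is
\begin{align*}
(2,-5),\ (2,-1),\ (2,1),\ (2,5),\ (4,1),\ (4,-1),
\end{align*}
with contents $2,1,2,2,8,2$. It is built from $S^4/\Z_{20}$ with loss $\frac1{18}$, so
\begin{align*}
q(M)\ge\frac15-\frac1{18}=\frac{13}{90}.
\end{align*}
This can be checked against (\ref{HT}). The only pieces with $W^+\ne0$ are the two blocks which
insert $(4,1)$ and $(4,-1)$, and their corners have orders $20,18,22$ and $22,8,18$. By the proof of
Proposition \ref{triangle}, such a block has
$\int|W^+|^2=4\pi^2(n_0^2+n_1^2+n_2^2)/(n_0n_1n_2)$. The two values add up to
$4\pi^2\cdot\frac{77}{180}$, and indeed
\begin{align*}
\frac{13}{90}+2\cdot\frac{77}{180}=1=2\chi(M)+3\tau(M).
\end{align*}

(2) $M=4\CP\#23\bCP$. Here $H=6$, $y=4$ and $s=2$, and this is the first case in which $y$ is
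lowered. The cycle is
\begin{align*}
(4,-9),\ (2,-9),\ (2,-1),\ (2,1),\ (2,9),\ (4,9),\ (6,1),\ (6,-1),
\end{align*}
with contents $2,4,1,4,2,2,12,2$. It is built from $S^4/\Z_{72}$ with loss $\frac1{150}$, so
$q(M)\ge\frac{11}{225}$.

Theorem \ref{main} does not decide whether an exotic copy of a manifold in (\ref{list}) can be
admissible, nor which of these manifolds carry Einstein metrics. It does show that any further
restriction on the homeomorphism type of a simply connected positive Einstein four-manifold must use
more than the signs of $Y$ and $\F$.

\end{document}
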